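\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\ME}{\mathcal{E}}
\newcommand{\MF}{\mathcal{F}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\un}{\mathrm{un}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Degenerate fixed points whose stability\\ is not decided by any jet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
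\maketitle

\begin{abstract}
We give an explicit finite jet of a vector field in $\R^4$ with the following property: every jet that extends it belongs both to a polynomial vector field with an asymptotically stable equilibrium and to one with an unstable equilibrium. Hence Lyapunov stability is not almost finitely determined in any dimension $n\ge4$. The vector fields with this jet have a formal stable surface, and all their truncated normal forms of high order are asymptotically stable. Nevertheless, the generic analytic one is unstable and has no true invariant surface corresponding to the formal one. We obtain analogous results for diffeomorphisms, which in the differentiable case can be taken tangent to the identity.
\end{abstract}

\section{Introduction}

When the linear part at a fixed point has neutral eigenvalues, the local dynamics has to be read from the nonlinear terms. The usual theorems on such points say that, if finitely many Taylor coefficients satisfy certain conditions, then the point is stable, or is unstable, or has an invariant manifold of a given kind. In this paper we find singularities of finite codimension whose stability cannot be decided by any theorem of this form.

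Our starting point is the theory of stable manifolds of parabolic points, which goes back to McGehee's work on escape orbits in Celestial Mechanics \cite{McG}. These manifolds are now usually obtained in two steps. One solves the invariance equation formally up to a high order, and then one proves that there is a true solution close to the approximation. Cuf\'i-Cabr\'e and Fontich \cite{CF} do this for the invariant curves of planar maps with a nilpotent parabolic point, in the analytic and differentiable cases. Curves of maps tangent to the identity are treated in \cite{BFLM}, and manifolds of higher dimension, under hypotheses on the leading terms, in \cite{BFM}. For curves the second step is known to work in great generality. Le Gal and Sanz \cite{LS} prove that every formal invariant curve of a smooth vector field, not contained in its formal singular set, has a trajectory asymptotic to it. A counterpart for biholomorphisms is given in \cite{LRSV}.

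One would like to know whether this scheme always succeeds, apart from infinitely degenerate cases. More generally, one asks whether finitely many coefficients settle at least the stability of the point. Arnold \cite{Ar1} made the latter question precise (see also \cite{AI}). A jet is called \emph{neutral} if it has both a stable and an unstable representative. His notion of a solvable local problem has two parts. The sets of stable, unstable and neutral $l$-jets should be semialgebraic, and the codimension of the set of neutral $l$-jets should tend to infinity with $l$. The second property is called \emph{almost finite determinacy}.

The first property fails for the stability problem \cite{Ar2}, even if one allows semianalytic sets \cite{Il}. It has recently been proved that the problem is also algorithmically undecidable \cite{Ko,SLL}. These results show that stability criteria are complicated. They leave open the possibility that a finite jet decides the question outside a set of infinite codimension.

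The closest results we know on the second property concern the topological type. Takens \cite{Ta} and Dumortier \cite{Du} found jets such that none of their prolongations determines it. A jet can, however, decide stability without determining the topological type. Douady \cite{Do} showed that the Taylor series does not decide the stability of elliptic fixed points of smooth symplectic maps, but symplectic germs have infinite codimension among all germs. We are not aware of an earlier counterexample to almost finite determinacy for stability, even in the $C^\infty$ class.

Here we give one in the class of polynomial vector fields. It also shows that the passage from formal to true stable manifolds breaks down for surfaces, and that in a stratum of finite codimension it does so generically.

The mechanism is as follows. A point $u$ of the plane turns slowly around the origin and spends most of the time near the two halves of an axis. It drives a fast oscillator $z$, which is damped near one half-axis and excited near the other. If the plane $z=0$ is invariant, the damping prevails and $u$ spirals to the origin. If not, each passage from the first half-axis to the second leaves an exponentially small oscillation. This is amplified until it saturates, and then it pushes $u$ outwards. The behaviour in one passage is the delayed loss of stability of Shishkova and Neishtadt \cite{Sh,Ne}. The idea of breaking the symmetry of a normal form beyond all orders is already present in \cite{Ta,Du}. We never compute the exponentially small term. We force it to be nonzero at one scale, and the maximum principle then bounds it from below at all smaller scales.

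The main results are Theorem \ref{thm:an}, for polynomial and analytic vector fields, and Theorem \ref{thm:sm}, for differentiable ones. They are stated in Section \ref{sec:stat}, where we also deduce the results for maps and for higher dimensions. Section \ref{sec:formal} contains the formal computations. The differentiable case is treated in Section \ref{sec:diff} and the analytic one in Section \ref{sec:an}. The lemmas used in these two sections are proved in Section \ref{sec:tech}, and we end with some conclusions.

\section{Statement of the main results}\label{sec:stat}

\subsection{The model}

We write the points of $\R^4$ as $w=(u,z)$, with $u=(x,y)$ and $z=(z_1,z_2)$. We put $\rho=|u|$, and $J$ denotes the rotation of angle $\pi/2$ in $\R^2$. Throughout the paper
\[
m=50,\qquad k=4m+8 .
\]
We have not tried to optimise these values. The model is the polynomial vector field $V_0$, of degree $2m+3$, given by
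\begin{equation}\label{model}
\begin{aligned}
\dot u&=-(y^2+\rho^{2m})\,Ju+\rho^{2m}(|z|^2-\rho^2)\,u,\\
\dot z&=Jz+(x-\rho^2-|z|^2)\,z .
\end{aligned}
\end{equation}
Its eigenvalues at the origin are $0,0,i,-i$. We denote by $j^lV$ the Taylor polynomial of degree $l$ of $V$ at the origin, and we use superscripts for the components of a vector field. Stability always refers to the origin and is meant in the sense of Lyapunov.

\subsection{The invariance equation}

The graph $z=h(u)$ of a function defined near $u=0$ is \emph{invariant} if the orbits of its points stay on it, in both directions of time, while $u$ remains in a fixed neighbourhood of $0$. For $h$ of class $C^1$ this means that
\begin{equation}\label{inv}
\ME(h)(u):=V^z(u,h(u))-Dh(u)\,V^u(u,h(u))
\end{equation}
vanishes. We shall see in Section \ref{sec:formal} that, if $j^kV=V_0$, then $\ME(h)=0$ has a formal solution $h=O(|u|^{k+1})$. The dynamics on it satisfies $\dot\rho=-\rho^{2m+3}+O(\rho^{2m+4})$. So $V$ has a formal stable surface tangent to the plane $z=0$.

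\subsection{Main results}

\begin{theorem}\label{thm:an}
Let $V$ be a real analytic vector field near $0\in\R^4$ with $j^kV=V_0$, and let $l\ge k$.
\begin{enumerate}
\item[(a)] There exist polynomial vector fields $V_\st$ and $V_\un$ with $j^lV_\st=j^lV_\un=j^lV$ such that $V_\st$ is asymptotically stable and $V_\un$ is unstable.
\item[(b)] If $V$ is stable, then $V+y^N\partial_{z_1}$ is unstable for every sufficiently large $N$.
\item[(c)] Let $0<b<1$. Consider the real analytic vector fields with $l$-jet $j^lV$ which are holomorphic and bounded on the ball of radius $b$ of $\C^4$, with the supremum norm. An open and dense subset of them are unstable.
\end{enumerate}
The unstable vector fields provided by (a), (b) and (c) have no invariant graph $z=h(u)$ with $h(u)=O(|u|)$.
\end{theorem}

In the differentiable case even the whole Taylor series leaves the question open, and the linear part can be taken to be zero.

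\begin{theorem}\label{thm:sm}
Let $W$ be a $C^\infty$ vector field near $0\in\R^4$ such that either $j^kW=V_0$ or $j^{k+2}W=|w|^2V_0$. Then there exist $C^\infty$ vector fields $W_\st$ and $W_\un$, with the same Taylor series as $W$, such that $W_\st$ is asymptotically stable and $W_\un$ is unstable.
\end{theorem}

\begin{remark}
The condition $j^kV=V_0$ consists of finitely many affine equations. By the implicit function theorem, a family with enough parameters that meets it transversally keeps meeting it after a small perturbation. Thus these equilibria cannot be avoided in generic families.
\end{remark}

\begin{remark}
Since $V_0$ commutes with the rotations of the $z$ plane, it is in Poincar\'e--Dulac normal form. If $j^kV=V_0$, then $V$ can be normalised by a formal change $\mathrm{id}+O(|w|^{k+1})$. Every truncation of degree $l\ge k$ of this normal form has $k$-jet $V_0$ and leaves $z=0$ invariant. By Proposition \ref{prop:stable} below, all these truncations are asymptotically stable, even when $V$ is unstable.
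\end{remark}

\subsection{Maps and higher dimensions}

\begin{corollary}\label{cor:n}
Let $n\ge4$. There is a constant $d$ such that, for every $l\ge k$, the set of neutral $l$-jets of vector fields in $\R^n$ contains an affine subspace of codimension $d$. This holds in the polynomial, analytic and $C^\infty$ classes. In particular, Lyapunov stability is not almost finitely determined.
\end{corollary}

\begin{proof}
For $n=4$ this is Theorem \ref{thm:an}(a). For $n>4$ we use coordinates $(w,v)\in\R^4\times\R^{n-4}$, and we take any polynomial vector field $X$ with $k$-jet $(V_0(w),-v)$. Let $g(w)=O(|w|^{k+1})$ be the Taylor polynomial of degree $l$ of its centre manifolds. The invariance error of the graph $v=g(w)$ is a polynomial in $w$ of order greater than $l$. Subtracting it from $X^v$, we make the graph invariant without changing $j^lX$.

The vector field $V$ induced on the graph has $k$-jet $V_0$. Let $Y$ be either $V_\st-V$ or $V_\un-V$. Adding $(Y,Dg\,Y)$ to $X$ preserves the $l$-jet and the invariance of the graph, and it replaces $V$ by $V_\st$ or $V_\un$. Since the other eigenvalues are negative, the equilibrium is asymptotically stable or unstable according to its behaviour on the centre manifold \cite{Ca}.
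\end{proof}

Let $F_0$ and $F_1$ be the time-one maps of $V_0$ and $|w|^2V_0$. The origin is a parabolic fixed point of $F_1$, with $DF_1(0)=\mathrm{Id}$.

\begin{corollary}
Every finite jet of a map which extends $j^kF_0$ is the jet of two analytic diffeomorphisms, one asymptotically stable and the other unstable. Every formal map which extends $j^{k+2}F_1$ is the Taylor series of two $C^\infty$ diffeomorphisms, one asymptotically stable and the other unstable.
\end{corollary}

\begin{proof}
A vector field and its time-one map have the same stability properties. So it suffices to show that the given jet, or series, is that of the time-one map of a vector field to which Theorem \ref{thm:an} or \ref{thm:sm} applies.

Suppose we add a homogeneous term $Y$ of degree $j\ge2$ to a vector field with linear part $A$. The $(j-1)$-jet of its time-one map does not change, and the term of degree $j$ changes by $\int_0^1e^{(1-t)A}Y(e^{tA}w)\,dt$. For $A=0$ this operator on $Y$ is the identity. For $A=DV_0(0)$ its eigenvalues are nonzero multiples of the numbers $\int_0^1e^{i\nu t}dt$, $\nu\in\mathbb Z$, and none of these vanishes. Hence we can prescribe the terms of the map degree by degree. In the $C^\infty$ case we then apply Borel's lemma.
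\end{proof}

\section{Formal approximation of the invariant surface}\label{sec:formal}

We denote by $\MO_j$ the class of functions $f$, of the variable $u$ or $w$, which are $C^\infty$ in a punctured neighbourhood of the origin and satisfy $|\partial^\alpha f(\cdot)|\le C_\alpha|\cdot|^{j-|\alpha|}$ for every $\alpha$. A function which belongs to all the classes $\MO_j$ extends to a $C^\infty$ function which is flat at the origin.

\begin{proposition}\label{prop:formal}
Let $V-V_0\in\MO_{k+1}$.
\begin{enumerate}
\item[(a)] For each $l\ge k$ there is $h_l\in\MO_{k+1}$ with $\ME(h_l)\in\MO_{l+1}$ and $h_{l+1}-h_l\in\MO_{l+1}$. If $V$ is $C^\infty$, or a polynomial, so is $h_l$.
\item[(b)] There is $h\in\MO_{k+1}$ such that $\ME(h)$ is $C^\infty$ and flat at the origin.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $V^z-Jz\in\MO_2$ and $V^u\in\MO_3$. Hence, if $h\in\MO_{k+1}$ and $\delta\in\MO_j$ with $j\ge k+1$,
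\begin{equation}\label{step}
\ME(h+\delta)-\ME(h)-J\delta\in\MO_{j+1}.
\end{equation}
Since $\ME(0)\in\MO_{k+1}$, we obtain (a) by taking $h_k=0$ and $h_{l+1}=h_l-J^{-1}\ME(h_l)$.

For (b), let $\chi$ be a cut-off function equal to $1$ near $0$, and put $h=\sum_{l\ge k}\chi(u/\varepsilon_l)(h_{l+1}-h_l)$. We choose $\varepsilon_l\to0$ so fast that the derivatives of order $|\alpha|\le l$ of the $l$-th term are bounded by $2^{-l}|u|^{l-|\alpha|}$. Then $h-h_l\in\MO_{l+1}$, and \eqref{step} gives $\ME(h)\in\MO_{l+1}$ for all $l$.
\end{proof}

\begin{remark}\label{rem:shear}
For any $h\in\MO_{k+1}$, the graph of $h$ is invariant by $V-(0,\ME(h))$. In the variables $(u,z-h(u))$ this vector field takes the form $V_0+P$, with
\[
P=O(|w|^{k+1}),\qquad DP=O(|w|^k),\qquad P^z(u,0)=0 .
\]
This change of variables does not affect vector fields of the form $f(u)\partial_{z_1}$.
\end{remark}

\section{The differentiable case}\label{sec:diff}

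This section contains the real part of the argument, which is common to both theorems, and the proof of Theorem \ref{thm:sm}.

We say that a $C^1$ vector field $V=V_0+P$ is \emph{admissible} if, for some $b,M>0$,
\[
|P(w)|\le M|w|^{k+1},\qquad |DP(w)|\le M|w|^k\qquad\text{for } |w|<b .
\]
It is \emph{holomorphically admissible} if it is real analytic and these bounds hold on the complex ball. The positive constants $c$ and $C$ may change from line to line, and depend only on $b$ and $M$. Unless otherwise stated, the same is true of the thresholds implicit in the word ``small''.

\subsection{The return map and the stable vector fields}

Let $\theta$ be the polar angle of $u$, and let
\[
\MC=\{\rho>0,\ |z|^2\le2\rho\},\qquad \Sigma=\MC\cap\{x=0,\ y>0\}.
\]

\begin{lemma}\label{lem:turn}
Let $V$ be admissible.
\begin{enumerate}
\item[(a)] Orbits do not leave $\MC$ in forward time while $\rho$ is small. In $\MC$ we have $|P|+|DP|\le C\rho^{2m+4}$ and
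\begin{align}
\tfrac{d}{dt}\log\rho&=\rho^{2m}(|z|^2-\rho^2)+O(\rho^{2m+3}),\label{eq:rho}\\
\dot\theta&=-(y^2+\rho^{2m})+O(\rho^{2m+3}),\label{eq:theta}\\
\tfrac{d}{dt}|z|&=(x-\rho^2-|z|^2)|z|+O(|P^z|)\quad\text{(almost everywhere)}.\label{eq:z}
\end{align}
\item[(b)] If $|w|$ is small and $|z|^2>2\rho$, then $\frac{d}{dt}|z|^2\le-\frac12|z|^4$.
\item[(c)] An orbit which starts in $\Sigma$ with $\rho=s$ small returns to $\Sigma$. Each quarter of this turn takes a time between $cs^{-m-1}$ and $Cs^{-m-1}$, and $\rho=s(1+O(s^m))$ during the whole turn. The same estimates hold backwards, as long as the orbit is in $\MC$.
\end{enumerate}
\end{lemma}

We denote by $\Pi$ the resulting return map to $\Sigma$. It is continuous, because $\dot\theta<0$.

\begin{proposition}\label{prop:stable}
If $V$ is admissible and $P^z(u,0)=0$, then $V$ is asymptotically stable.
\end{proposition}

\begin{proof}
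By Lemma \ref{lem:turn}(b), an orbit which starts near the origin and outside $\MC$ has decreasing $|z|$ and $\rho<|z|^2/2$, until it enters $\MC$. If it never enters, it tends to the origin. So it is enough to study the orbits in $\MC$. There $|P^z|\le C\rho^{2m+4}|z|$.

Consider the function
\[
\Phi=-\rho^{-m}\arctan(y/\rho^m)
\]
of the variables $(y,\rho)$. It satisfies $\partial_y\Phi=-(y^2+\rho^{2m})^{-1}$ and $\partial_\rho\Phi=O(\rho^{-m-1})$. We also have $\dot y=-(y^2+\rho^{2m})x+O(\rho^{2m+1}|y|)+O(\rho^{2m+4})$ and $\dot\rho=O(\rho^{2m+2})$. Since $|y|/(y^2+\rho^{2m})\le\rho^{-m}$, it follows that $\dot\Phi=x+O(\rho^4)$. Thus, unless $z\equiv0$, \eqref{eq:z} gives
\begin{equation}\label{eq:lyap}
\tfrac{d}{dt}(\log|z|-\Phi)\le-\tfrac12\rho^2-|z|^2 .
\end{equation}

Let $\rho(0)=s$ be small, and put $I(t)=\int_0^t|z|^2$. As long as $s/2\le\rho\le2s$ we have $|\Phi|\le Cs^{-m}$, and \eqref{eq:lyap} yields
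\[
\tfrac{d}{dt}e^{2I}=2|z|^2e^{2I}\le4s\exp\big(Cs^{-m}-s^2t/4\big).
\]
Therefore $I(t)\le Cs^{-m}$, and by \eqref{eq:rho}
\[
\log(\rho(t)/s)\le Cs^m-cs^{2m+2}t .
\]
Hence $\rho$ reaches $s/2$ in finite time, without having reached $2s$. Repeating the argument, we see that $\rho(t)\le2s$ for all $t\ge0$ and that $\rho(t)\to0$. Since $|z|^2\le2\rho$, the result follows.
\end{proof}

\subsection{The functional equation}

We now study the passage through $\Sigma$, which takes the orbits from the region where $z$ is damped to the region where it is excited. Let $Q\ge4$ be an absolute constant, to be fixed in Section \ref{sec:an}. For small $r>0$ we put
\[
T=r^{-10},\qquad\eta=T^{-5},\qquad D_r=\Big\{s\in\C:\ \frac{r}{2Q}<|s|<5r,\ |\arg s|<\frac\pi8\Big\}.
\]
Given $s\in D_r$, we replace $u$ by the time-dependent variable $\xi=(\xi_1,\xi_2)$ defined by
\begin{equation}\label{xi}
\rho=s+\xi_1,\qquad\tau=\rho^2t+\xi_2,\qquad(x,y)=\frac{\rho}{\sqrt{1+\tau^2}}\,(\tau,1).
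\end{equation}
Thus $\tau=x/y$, and $\xi(0)=0$ means that $u(0)=(0,s)$. For a general admissible $V$ we only use real values of $s$, $\xi$ and $z$. If $V$ is holomorphically admissible they may be complex, and then $|z|^2$ in \eqref{model} is read as $z\cdot z=z_1^2+z_2^2$. Time is always real.

In these variables the equations are
\begin{equation}\label{sys}
\dot\xi=G(t,\xi,z),\qquad\dot z=(J+\lambda(t))z+H(t,\xi,z),
\end{equation}
where $\lambda(t)=s^3t\,(1+s^4t^2)^{-1/2}-s^2$. The fundamental matrix of the linear part of the second equation is $E(t)=\exp(tJ+\int_0^t\lambda)$. It is a unitary matrix multiplied by $a(t)=\exp\Re\int_0^t\lambda$.

\begin{lemma}\label{lem:GH}
Let $|t|\le2T$ and $|\xi|\le\eta$. If $|z|^2\le20r$, then $|G|\le CT^{-8}$. On the set $|\xi|,|z|\le\eta$ we also have $|H|\le CT^{-8}$, and $G$ and $H$ are Lipschitz in $(\xi,z)$ with constant $CT^{-3}$. Moreover,
\begin{equation}\label{weight}
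a(t')\le2a(t)\quad\text{if $t'$ lies between $0$ and $t$},\qquad a(\pm T)\ge e^{crT}.
\end{equation}
\end{lemma}

For each sign we look for the solution of \eqref{sys}, on the interval between $0$ and $\pm T$, such that $\xi(0)=0$ and $z(\pm T)=0$. That is, we solve
\begin{equation}\label{fixed}
\xi(t)=\int_0^tG\,dt',\qquad z(t)=-\int_t^{\pm T}E(t)E(t')^{-1}H\,dt',
\end{equation}
where $G$ and $H$ are evaluated at $(t',\xi(t'),z(t'))$.

\begin{lemma}\label{lem:bvp}
Equation \eqref{fixed} has a unique solution $(\xi^\pm,z^\pm)$ with $|\xi^\pm|,|z^\pm|\le\eta$, and this solution is $O(T^{-7})$. It depends continuously on $V$, for fixed $b$ and $M$. It is holomorphic in $s\in D_r$ if $V$ is holomorphically admissible.

If $(\xi,z)$ is any solution of \eqref{sys} on the same interval, with $\xi(0)=0$ and $|\xi|,|z|\le\eta$, then
\begin{equation}\label{close}
|z(0)-z^\pm(0)|\le e^{-crT}.
\end{equation}
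\end{lemma}

\begin{definition}
The \emph{mismatch} of $V$ at scale $r$ is $\mu_r(s)=z^+(0)-z^-(0)$.
\end{definition}

Note that $|\mu_r|\le1$. If $P^z(u,0)=0$, then $z^\pm=0$ by uniqueness, and so $\mu_r=0$. The next lemma says that a mismatch which is not extremely small makes the orbit move outwards.

\begin{lemma}\label{lem:gain}
There is $c_1>0$ with the following property. Let $r$ be small, and let $s\in D_r$ be real with $|\mu_r(s)|\ge e^{-r^{-7}}$. Consider an orbit which lies in $\MC$ for $-2T\le t\le0$ and has $u(0)=(0,s)$. Then $|z|^2\ge cs$ at some moment of the next turn, and the orbit returns to $\Sigma$ with $\rho\ge s(1+c_1s^m)$.
\end{lemma}

To create a mismatch we use a term which acts, along the passage, as a short impulse.

\begin{lemma}\label{lem:kick}
Let $V$ and $V+f(u)\partial_{z_1}$ be admissible, with the same $b$ and $M$, and let $\mu_r$ and $\tilde\mu_r$ be their mismatches. Suppose that either
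\[
f=y^N\ \text{ and }\ r=N^{-1/5},\qquad\text{or}\qquad f=\exp\big(-\rho^{-1}-x^2\rho^{-7}\big).
\]
If $r$ is small, then $|\tilde\mu_r(r)-\mu_r(r)|>2e^{-r^{-6}}$.
\end{lemma}

\subsection{A criterion for instability}

\begin{definition}\label{def:split}
An admissible vector field \emph{splits} if, for every $\kappa>0$ and every sufficiently small $\sigma>0$, there exist $r$ and $s\in[\sigma(1-\kappa\sigma^m),\sigma]\cap D_r$ such that $|\mu_r(s)|\ge e^{-r^{-7}}$. Here the threshold for $\sigma$ may depend on $\kappa$ and on the vector field.
\end{definition}

\begin{proposition}\label{prop:unstable}
If $V$ splits, then it is unstable and has no invariant graph $z=h(u)$ with $h(u)=O(|u|)$.
\end{proposition}

\begin{proof}
Suppose that $V$ is stable, and take $\kappa=c_1/4$. Let
\[
\Gamma_0=\{x=0,\ 0<y\le\delta,\ z=0\}\subset\Sigma .
\]
By stability we can choose $\delta$ so that $\rho$ stays, along all the forward orbits of $\Gamma_0$, as small as Lemmas \ref{lem:turn} and \ref{lem:gain} and Definition \ref{def:split} require. Then the curves $\Gamma_n=\Pi^n(\Gamma_0)$ are defined for all $n$. Each of them is connected and tends to the origin at one end. So the values of $\rho$ on $\Gamma_n$ fill an interval $(0,\sigma_n]$.

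Let $n\ge1$. Definition \ref{def:split} provides $r$ and $s\in[\sigma_n(1-\kappa\sigma_n^m),\sigma_n]$ with $|\mu_r(s)|\ge e^{-r^{-7}}$. There is a point of $\Gamma_n$ with $\rho=s$. Its orbit has just spent a whole turn in $\MC$, and a turn lasts more than $2T$. Lemma \ref{lem:gain} gives
\[
\sigma_{n+1}\ge s(1+c_1s^m)\ge\sigma_n\big(1+\tfrac12c_1\sigma_n^m\big).
\]
Hence $\sigma_n$ is unbounded, which is a contradiction.

Now suppose that there is an invariant graph with $h(u)=O(|u|)$. Near the origin it is contained in $\MC\cup\{0\}$. Take $s$ small with $|\mu_r(s)|\ge e^{-r^{-7}}$, and consider the point of the graph over $(0,s)$. By Lemma \ref{lem:turn}(c), its orbit stays on the graph during one turn in each direction of time, with $|z|=O(s)$. This contradicts the inequality $|z|^2\ge cs$ of Lemma \ref{lem:gain}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sm}}

Put $V=W$ in the first case and $V=|w|^{-2}W$ in the second. In both cases $V-V_0\in\MO_{k+1}$. Let $h$ be given by Proposition \ref{prop:formal}(b), let $f=\exp(-\rho^{-1}-x^2\rho^{-7})$, and define
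\[
V_\st=V-(0,\ME(h)),\qquad V_\un=V_\st+f\,\partial_{z_1}.
\]
Both differ from $V$ by $C^\infty$ flat terms.

In the variables of Remark \ref{rem:shear} both vector fields are admissible, and $V_\st$ leaves $z=0$ invariant. So $V_\st$ is asymptotically stable by Proposition \ref{prop:stable}, and its mismatch is zero. By Lemma \ref{lem:kick}, the mismatch of $V_\un$ satisfies $|\mu_r(r)|\ge e^{-r^{-7}}$ for all small $r$. Thus $V_\un$ splits, and it is unstable by Proposition \ref{prop:unstable}.

This settles the first case. In the second one we take $W_\st=|w|^2V_\st$ and $W_\un=|w|^2V_\un$. They differ from $W$ by $C^\infty$ flat terms, and they have the same oriented orbits as $V_\st$ and $V_\un$. \qed

\section{The analytic case}\label{sec:an}

A polynomial perturbation acts as an impulse at one scale only. To obtain instability we have to carry the lower bound for the mismatch to all smaller scales. We do so by means of the following estimates.

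\begin{lemma}\label{lem:pot}
Let $g:D_1\to\C^2$ be holomorphic, with $|g|\le1$.
\begin{enumerate}
\item[(a)] There is an absolute constant $c_0>0$, independent of $Q$, such that
\[
\max_{[1,2]}\log|g|\le c_0Q^{-5}\max_{[1/Q,\,2/Q]}\log|g| .
\]
\item[(b)] There is $c>0$, depending only on $Q$, such that for every interval $I\subset[1/Q,2]$ of small length $\delta$,
\[
\max_{[1,2]}\log|g|\le\frac{c}{\log(1/\delta)}\max_I\log|g| .
\]
\end{enumerate}
\end{lemma}

We now fix $Q=\max\{4,\,2/c_0\}$.

\begin{proposition}\label{prop:prop}
There is $r_0>0$, depending only on $b$ and $M$, with the following property. If $V$ is holomorphically admissible and $|\mu_{r_1}(r_1)|\ge\exp(-r_1^{-6})$ for one value $r_1<r_0$, then $V$ splits.
\end{proposition}

\begin{proof}
Put $L(r)=-\log\max_{[r,2r]}|\mu_r|$. We claim that
\begin{equation}\label{ind}
L(r)\le r^{-6}\qquad\text{for }r=r_1Q^{-j},\quad j\ge0 .
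\end{equation}
This holds for $j=0$ by hypothesis. Assume it for some $r$, and let $r'=r/Q$. Lemma \ref{lem:pot}(a), applied to $g(s)=\mu_r(rs)$, gives
\[
-\log\max_{[r',2r']}|\mu_r|\le c_0^{-1}Q^5r^{-6}\le\tfrac12(r')^{-6}.
\]

For $s\in[r',2r']$, the solutions of \eqref{fixed} at scale $r'$ solve the same system \eqref{sys} as those at scale $r$. They are defined on longer intervals and they are $O(T^{-7})$, with $T=r^{-10}$. Hence \eqref{close} applies to them, and
\[
|\mu_{r'}(s)-\mu_r(s)|\le2\exp(-cr^{-9}).
\]
If $r_0$ is small we conclude that
\[
\max_{[r',2r']}|\mu_{r'}|\ge\exp\big(-\tfrac12(r')^{-6}\big)-2\exp(-cr^{-9})\ge\exp\big(-(r')^{-6}\big).
\]
This proves \eqref{ind}.

Now let $\kappa>0$ and let $\sigma$ be small. Choose $r=r_1Q^{-j}$ with $r/Q\le\sigma/2<r$. The interval $I=[\sigma(1-\kappa\sigma^m),\sigma]$ is contained in $[r/Q,2r]$, and its length divided by $r$ is comparable to $\kappa r^m$. By \eqref{ind} and Lemma \ref{lem:pot}(b),
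\[
-\log\max_I|\mu_r|\le Cr^{-6}\log\frac{1}{\kappa r^m}\le r^{-7}
\]
when $\sigma$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:an}]
Let $V$ be holomorphic and bounded on the ball of radius $b<1$, with $j^kV=V_0$. By Cauchy's estimates, all the vector fields with this $k$-jet which are close to $V$ in the supremum norm are holomorphically admissible on the ball of radius $b/2$, with a common constant $M$. The vector fields $V_N=V+y^N\partial_{z_1}$ converge to $V$ in this norm.

Let $N>l$ be so large that $r=N^{-1/5}$ is small. By Lemma \ref{lem:kick}, at least one of $V$ and $V_N$ satisfies
\[
|\mu_r(r)|>e^{-r^{-6}} .
\]
This is an open condition, by Lemma \ref{lem:bvp}. By Propositions \ref{prop:prop} and \ref{prop:unstable}, it implies instability and the absence of invariant graphs with $h(u)=O(|u|)$. Since $V$ was arbitrary, this proves (c). If $V$ is stable, the condition must hold for $V_N$, which proves (b).

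For (a), we apply Proposition \ref{prop:formal}(a) to the polynomial $j^lV$ and we set
\[
V_\st=j^lV-(0,\ME(h_l)).
\]
This is a polynomial vector field with the same $l$-jet as $V$. It is asymptotically stable by Remark \ref{rem:shear} and Proposition \ref{prop:stable}. By (b), we can take $V_\un=V_\st+y^N\partial_{z_1}$ with $N>l$ large.
\end{proof}

\section{Proofs of the technical results}\label{sec:tech}

\subsection{The turn and the passage}

\begin{proof}[Proof of Lemma \ref{lem:turn}]
In $\MC$ we have $|w|\le C\rho^{1/2}$, so $|P|+|DP|\le C\rho^{k/2}=C\rho^{2m+4}$. Formulas \eqref{eq:rho}--\eqref{eq:z} follow from \eqref{model}. By \eqref{eq:rho}, $\rho$ cannot vanish in finite time. At the points where $|z|^2=2\rho$,
\[
\tfrac{d}{dt}(|z|^2-2\rho)\le2(\rho-2\rho)\,2\rho+O(\rho^3)<0 .
\]
This proves (a).

If $|z|^2>2\rho$, then $|w|\le C|z|$ and
\[
\tfrac{d}{dt}|z|^2\le2(\rho-|z|^2)|z|^2+C|z|^{k+2}\le-|z|^4+C|z|^{k+2},
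\]
which gives (b).

Finally, while $s/2\le\rho\le2s$, \eqref{eq:theta} shows that $-\dot\theta$ is comparable to $s^2\sin^2\theta+s^{2m}$. Moreover,
\[
\int_0^{\pi/2}\frac{d\theta}{s^2\sin^2\theta+s^{2m}}=\frac{\pi}{2s^m\sqrt{s^2+s^{2m}}},
\]
which is comparable to $s^{-m-1}$. During such a time $\log\rho$ changes by $O(s^m)$, because its derivative is $O(s^{2m+1})$. So $\rho$ does remain in $[s/2,2s]$ for a whole turn, and (c) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:GH}]
First let $\xi\in\C^2$ range over the larger set $|\xi|\le T^{-2}$. Then $\tau=s^2t+O(r/T)$ and $\tau^2=s^4t^2+O(r^3)$. Since $\Re s^4>0$, we get $\Re(1+\tau^2)\ge1/2$ and $|1+\tau^2|\ge c(1+|\tau|^2)$. Hence $x$ and $y$ are holomorphic functions of $\xi$. Using $|\tau|\le Cr^2T$, we obtain
\[
|x|,|y|\le Cr,\qquad|y|\ge1/T .
\]
By Cauchy's estimates, on $|\xi|\le\eta$ a derivative with respect to $\xi$ multiplies the bounds for $x$, $y$, $1/y$ and $\rho^{\pm1}$ by at most $CT^2$.

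From \eqref{model} and $\tau=x/y$ we compute
\[
\dot\rho=\rho^{2m+1}(z\cdot z-\rho^2)+\frac{xP^x+yP^y}{\rho},\qquad
\dot\tau=\rho^2+\frac{\rho^{2m+2}+yP^x-xP^y}{y^2}.
\]
By \eqref{xi},
\[
G=\big(\dot\rho,\ \dot\tau-\rho^2-2t\rho\dot\rho\big),\qquad H=(x-\rho^2-\lambda(t)-z\cdot z)\,z+P^z .
\]
If $|z|^2\le20r$, then $P$ and $DP$ are $O(r^{2m})=O(T^{-10})$. So $G=O(T^{-8})$, and its derivatives with respect to $(\xi,z)$ are $O(T^{-6})$. The function $x-\rho^2-\lambda(t)$ vanishes at $\xi=0$, and its derivative with respect to $\xi$ is $O(T^2)$. Therefore, for $|\xi|,|z|\le\eta=T^{-5}$, we have $H=O(T^{-8})$, and its derivatives are $O(T^{-3})$.

It remains to prove \eqref{weight}. The function $s^3t(1+s^4t^2)^{-1/2}$ is odd in $t$, and its modulus is comparable to $\min\{r^3|t|,r\}$. For $t>0$ its argument lies between $\arg s$ and $3\arg s$, so it is less than $3\pi/8$ in absolute value. Hence
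\[
\operatorname{sign}(t)\Re\lambda(t)\ge c\min\{r^3|t|,r\}-Cr^2 .
\]
The right-hand side is negative only for $|t|\le C/r$, and the integral of its negative part is $O(r)$. It is at least $cr/2$ for $|t|\ge r^{-2}$. This gives both inequalities in \eqref{weight}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bvp}]
In the second integral of \eqref{fixed}, $t$ lies between $0$ and $t'$. So $\|E(t)E(t')^{-1}\|\le2$ by \eqref{weight}. By Lemma \ref{lem:GH}, the right-hand side of \eqref{fixed} maps the ball of radius $\eta$ of the space of continuous functions into the ball of radius $CT^{-7}$, with Lipschitz constant $CT^{-2}$. The contraction principle gives existence, uniqueness, and the stated dependence on $V$ and $s$.

For the last statement, let $\Delta=(\Delta^\xi,\Delta^z)=(\xi-\xi^\pm,z-z^\pm)$. We use the weighted norm $\|\Delta\|_a=\sup_t|\Delta(t)|/a(t)$. Since $\Delta^\xi(0)=0$, \eqref{weight} gives $\|\Delta^\xi\|_a\le CT^{-2}\|\Delta\|_a$. The variation of constants formula from $t=\pm T$ gives
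\[
\|\Delta^z\|_a\le\frac{\eta}{a(\pm T)}+CT^{-2}\|\Delta\|_a .
\]
Hence $|\Delta^z(0)|\le\|\Delta\|_a\le2\eta/a(\pm T)\le e^{-crT}$.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:gain} and \ref{lem:kick}}

\begin{proof}[Proof of Lemma \ref{lem:gain}]
The orbit lies in $\MC$ from $t=-2T$ until the end of the next turn. The first estimate of Lemma \ref{lem:GH} shows that $\xi=O(T^{-7})$ for $|t|\le2T$. In particular, $\tau=s^2t+O(T^{-6})$ on this interval.

\emph{Before the passage.} We have $x\le0$ on $[-2T,0]$ and $x\le-cr$ on $[-2T,-T]$. By \eqref{eq:z}, $\frac{d}{dt}|z|\le x|z|+Cr^{2m+4}$. Hence
\[
|z(t)|\le e^{-crT}+CTr^{2m+4}\le\eta\qquad\text{for }-T\le t\le0 .
\]
If we also had $|z|\le\eta$ on $[0,T]$, then \eqref{close}, used with both signs, would give $|\mu_r(s)|\le2e^{-crT}<e^{-r^{-7}}$. So there is $t_1\in[0,T]$ with $|z(t_1)|>\eta$.

\emph{After the passage.} Let $t_2>0$ be the first time at which $y=0$. By Lemma \ref{lem:turn}(c), $t_2$ is comparable to $r^{-m-1}$, which is much larger than $T$. On $[0,t_2]$ the angle $\theta$ decreases from $\pi/2$ to $0$. Together with the formula for $\tau$, this gives
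\[
x\ge0\ \text{ on }[0,t_2],\qquad x\ge3\rho^2\ \text{ on }[C/r,t_2],\qquad x\ge cr\ \text{ on }[T,t_2].
\]
In particular, the integral of $x-3\rho^2$ over any subinterval of $[0,t_2]$ is at least $-Cr$. Since $r^{2m+4}/\eta=o(r^2)$, \eqref{eq:z} implies that
\begin{equation}\label{grow}
\tfrac{d}{dt}\log|z|\ge x-2\rho^2-|z|^2\qquad\text{whenever }|z|\ge\eta/2 .
\end{equation}
While $\eta/2\le|z|\le\eta$, the right-hand side is at least $x-3\rho^2$. So $|z|$ cannot decrease from $\eta$ to $\eta/2$ within $[0,t_2]$. Therefore \eqref{grow} holds on the whole of $[t_1,t_2]$. Integrating it,
\[
\int_{t_1}^{t_2}|z|^2dt\ge cr(t_2-T)-Cr^2t_2-\log(1/\eta)\ge cr^{-m}.
\]

As $t_2\le Cr^{-m-1}$, it follows that $|z|^2\ge cr$ at some moment. By \eqref{eq:rho}, the increment of $\log\rho$ over the turn is at least
\[
cr^{2m}\,r^{-m}-Cr^{2m+2}\,r^{-m-1}\ge cr^m .
\]
Since $r$ and $s$ are comparable, the lemma follows.
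\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kick}]
Take $s=r$. Let $\tilde u(t)$, $|t|\le T$, be the curve in the $u$ plane obtained by joining the two solutions of \eqref{fixed} for $V+f\partial_{z_1}$. Put
\[
\varphi(t)=f(\tilde u(t))>0,\qquad\MF=\int_{-T}^T\varphi(t)\,dt .
\]
The two vector fields have the same function $G$, and their functions $H$ differ by $(f,0)$. We subtract the corresponding equations \eqref{fixed}. The difference $\Delta$ of the solutions satisfies $\sup|\Delta|\le CT^{-2}\sup|\Delta|+2\MF$, so $\sup|\Delta|\le C\MF$. Evaluating the same equations at $t=0$, we get
\begin{equation}\label{mel}
\tilde\mu_r(r)-\mu_r(r)=-\int_{-T}^T\varphi(t)\,E(t)^{-1}\binom10\,dt+O(T^{-2}\MF).
\end{equation}

Along $\tilde u$ we have $\rho=r+O(T^{-7})$ and $\tau=r^2t+O(T^{-6})$. Hence $\varphi=A(1+o(1))e^{-\gamma}$ as $r\to0$, where in the two cases
\[
A=r^N,\quad\gamma=\frac{r^{-5}}{2}\log(1+\tau^2),\qquad\text{or}\qquad A=e^{-1/r},\quad\gamma=\frac{\rho^{-5}\tau^2}{1+\tau^2}.
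\]
In both cases $\gamma\le2$ for $|t|\le r^{1/2}$, and $\gamma\ge cr^{-1/2}$ for $|t|\ge r^{1/4}$. Thus $\MF\ge cAr^{1/2}$. The contribution of $|t|\ge r^{1/4}$ to $\MF$ is at most $CAT\exp(-cr^{-1/2})$, which is $o(\MF)$.

Moreover, $\|E(t)^{-1}\|\le2$ on $[-T,T]$, and $E(t)^{-1}=\mathrm{Id}+O(r^{1/4})$ for $|t|\le r^{1/4}$. So \eqref{mel} gives
\[
|\tilde\mu_r(r)-\mu_r(r)|\ge\MF/2\ge cAr^{1/2}.
\]
This is larger than $2e^{-r^{-6}}$ for small $r$, because $\log(1/A)\le r^{-5}\log(1/r)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:pot}}

We use the following form of the two-constants theorem (see \cite[Section 4.3]{Ra}). Let $\Omega$ be a bounded plane domain, let $I\subset\Omega$ be a closed segment or disc, and let $K\subset\Omega$ be compact. Then there is $c>0$ such that every subharmonic function $v\le0$ on $\Omega$ satisfies $\max_Kv\le c\max_Iv$. We apply it to $v=\log|g|$, and we may assume that $g\not\equiv0$.

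(a) Let $-L$ be the maximum of $v$ on $[1/Q,2/Q]$. The domain $\{1/2<Q|s|<3,\ |\arg s|<\pi/8\}$ is contained in $D_1$, and up to a homothety it does not depend on $Q$. So $v\le-cL$ on the arc $\{|s|=1/Q,\ |\arg s|\le\pi/10\}$, with an absolute constant $c$.

On the set $\{1/Q\le|s|\le4,\ |\arg s|\le\pi/10\}$ consider the harmonic function
\[
p(s)=Q^{-5}\big(|s|^{-5}-4^{-10}|s|^5\big)\cos(5\arg s).
\]
It is at most $1$ on the inner arc and vanishes on the rest of the boundary. By the maximum principle, $v\le-cLp$. Since $p\ge Q^{-5}/64$ on $[1,2]$, we obtain (a).

(b) Let $-L=\max_Iv$, and let $s_0$ be the midpoint of $I$. There is $d>0$, depending only on $Q$, such that the closed disc of centre $s_0$ and radius $d$ is contained in $D_1$. Let $q$ be the Green function of $\C\setminus I$ with pole at infinity, that is,
\[
q(s)=\log\big|\zeta+\sqrt{\zeta^2-1}\big|,\qquad\zeta=2(s-s_0)/\delta .
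\]
As $\delta\to0$, we have $q(s)=\log(4|s-s_0|/\delta)+o(1)$ uniformly for $|s-s_0|\ge d/2$.

Let $q_0$ be the minimum of $q$ on the circle $|s-s_0|=d$. The maximum principle on the disc minus $I$ gives $v\le-L(1-q/q_0)$. On the circle $|s-s_0|=d/2$, and hence inside it, this yields $v\le-cL/\log(1/\delta)$. The smaller disc contains one of finitely many fixed discs of radius $d/4$ centred on $[1/Q,2]$. One more application of the two-constants theorem proves (b). \qed

\section{Conclusions}

We have shown that, from dimension four on, there are equilibria of finite codimension whose stability is not determined by any of their jets. This is so even within the class of polynomial vector fields. In the differentiable class the full Taylor series does not determine it either, and the fixed point can be a parabolic point of a map tangent to the identity.

In dimension four, normal forms of every high order predict asymptotic stability for these equilibria, and the invariance equation has a formal solution which describes a stable surface. For the generic analytic vector field both predictions are wrong. Hence an \emph{a posteriori} theorem such as those of \cite{CF} cannot hold for surfaces without hypotheses on the normal dynamics, however accurate the approximation is.

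We do not know whether stability is almost finitely determined for vector fields in dimension three. Nor do we know whether Theorem \ref{thm:an} has an analogue with a zero or nilpotent linear part. The zero linear part of Theorem \ref{thm:sm} is obtained with flat corrections, which are not available in the analytic class.

\end{document}
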